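\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{system}{System}
\def\R{\mathbb{R}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}\def\F{\mathbb{F}}
\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}\def\cN{\mathcal{N}}\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}\def\cX{\mathcal{X}}\def\cY{\mathcal{Y}}\def\sP{\mathsf{P}}
\def\<{\langle}\def\>{\rangle}\def\d{{\rm d}}\def\eps{\varepsilon}\def\loc{{\rm loc}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Finite energy well-posedness by transport noise\\ for the 2D Euler equations}
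\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a single transport noise of Kraichnan type makes the 2D Euler equations strongly well-posed for every initial velocity in $L^2(\R^2)$. No integrability or sign condition is imposed on the vorticity, so vortex sheets are included; earlier uniqueness theorems required vorticity in $L^p$ with $p>1$. The same noise works for the logarithmically regularized Euler and the hypodissipative Navier--Stokes equations. Our hypothesis is an Osgood condition on the eddy viscosity of the noise. For the spectra $\<\xi\>^{-2}\log^{-2\gamma}(e+|\xi|)$ it reads $\gamma\le 3/4$, and this threshold is exact when adapted random forces are allowed: for $\gamma>3/4$, and for every rough power-law Kraichnan noise, we construct a force in the dual of the energy space with two distinct solutions starting from rest.
\end{abstract}

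\section{Introduction}

The subject of this paper is the vorticity equation of a planar ideal fluid with Stratonovich transport noise,
\begin{equation}\label{euler}
\d\omega+u\cdot\nabla\omega\,\d t+\circ\d W\cdot\nabla\omega=\curl F\,\d t,\qquad u=\curl^{-1}\omega,
\end{equation}
on $[0,T]\times\R^2$. Here $F$ is a divergence free body force. The Gaussian field $W$ is Brownian in time, and its spatial covariance $Q$ is given by $\hat Q(\xi)=g(\xi)P_\xi$, where $P_\xi$ projects onto $\xi^\perp$. Two families of spectra appear in the literature:
\begin{align}
g(\xi)&=\<\xi\>^{-2-2\alpha},&&\alpha\in(0,1),\label{power}\\
g(\xi)&=\<\xi\>^{-2}\log^{-2\gamma}(e+|\xi|),&&\gamma>1/2.\label{log}
\end{align}
When $W=0$, uniqueness holds for bounded vorticity \cite{Yud63}. It fails for vorticity in $L^p$, $p<\infty$, under a suitable force \cite{Vis} (see the preprint \cite{HQSZ} for the unforced problem), and it fails for vortex sheets \cite{Sze}. With noise, the following is known.
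\begin{itemize}
\item Galeati and Luo \cite[Theorem 1.1]{GL} proved weak existence and uniqueness in law for $\omega_0\in L^1\cap L^2\cap\dot H^{-1}$, for two modifications of \eqref{euler}: the logEuler equations with the noise \eqref{log}, and the hypodissipative Navier--Stokes equations with the noise \eqref{power}.
\item For \eqref{euler} itself with the noise \eqref{power}, Coghi and Maurelli \cite{CM} obtained weak existence for every $u_0\in L^2$. They proved pathwise uniqueness when also $\omega_0\in L^1\cap L^p$, for $p>3/2$ and suitable $\alpha$. Jiao and Luo \cite{JL} reached all $p>1$.
\item Bagnara and Galeati \cite{BG} proved strong well-posedness for $\omega_0\in L^p\cap\dot H^{-1}$ in the whole scaling (sub)critical range $p\ge 1/(1-\alpha)$. For $p\geq2$, Galeati, Luongo and Pappalettera \cite{GLP} replaced $\dot H^{-1}$ by a Lebesgue space of exponent below $2$.
\end{itemize}
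In these results solutions exist for all data of finite energy, but they are known to be unique only when $\omega_0\in L^p$ with $p>1$, for a noise that depends on $p$. We ask whether some noise gives uniqueness for \emph{all} data of finite energy, as viscosity does. We show that this is so, and we determine how rough such a noise has to be. To cover the models of \cite{GL} as well, we consider the following equation.

\begin{system}\label{sys}
Let $\gamma_0\ge0$, $\nu\ge0$, $\beta\in(0,2)$, and let $\cR$ be the Fourier multiplier with symbol $r(\xi)=\log^{-\gamma_0}(e+|\xi|)$. The equation is
\[
\d\omega+(\cR u)\cdot\nabla\omega\,\d t+\circ\d W\cdot\nabla\omega=(\curl F-\nu\Lambda^\beta\omega)\,\d t,\qquad u=\curl^{-1}\omega .
\]
The Euler equations \eqref{euler} correspond to $\gamma_0=\nu=0$.
\end{system}

The noise enters our statements through its \emph{eddy viscosity}
\[
\kappa(k):=\frac1{8\pi}\int_{|\eta|>k}g(\eta)\,\d\eta,\qquad k\ge0 .
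\]
\begin{assumption}\label{ass}
The function $g$ is continuous, positive, radial and integrable. Moreover $k^2g(k)\lesssim\kappa(k)$, and $k^2\kappa(k)\to\infty$ as $k\to\infty$.
\end{assumption}
This assumption is in force throughout, and both \eqref{power} and \eqref{log} satisfy it. Let $H$, $V$, $V'$ be the spaces of divergence free fields with norms
\[
\|u\|_H^2=\int r\,|\hat u|^2\,\d\xi,\qquad
\|u\|_V^2=\int r\kappa\<\xi\>^2|\hat u|^2\,\d\xi,\qquad
\|F\|_{V'}^2=\int\frac{r\,|\hat F|^2}{\kappa\<\xi\>^2}\,\d\xi .
\]
Thus $H=L^2$ when $\gamma_0=0$, and $H\supset L^2$ in general. An \emph{admissible force} is a sum $F=F_1+F_2$ of progressively measurable processes with paths in $L^1_tH$ and $L^2_tV'$ respectively. An \emph{energy solution} is a weak solution with paths in
\[
\cX:=L^\infty_tH\cap L^2_tV,
\]
see Definition \ref{def:sol}. This is the analogue of Leray's class. For \eqref{euler} with the noise \eqref{power} it is the class $\omega\in L^\infty_t\dot H^{-1}\cap L^2_tH^{-\alpha}$ of \cite{CM}.

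\begin{theorem}\label{thm:main}
Suppose that
\begin{equation}\label{S}
\lim_{k\to\infty}\frac{k^2g(k)}{\kappa(k)}=0
\end{equation}
and
\begin{equation}\label{O}
\int_1^\infty\kappa(k)^2\,\frac{\d k}k=\infty .
\end{equation}
Take any filtered probability space carrying $W$, any $\F_0$-measurable $u_0\in H$ and any admissible force $F$. Then the following hold.
\begin{itemize}
\item[i)] System \ref{sys} has an energy solution on this space, and any two energy solutions are indistinguishable.
\item[ii)] If $(u_0^n,F_1^n,F_2^n)\to(u_0,F_1,F_2)$ in probability in $H\times L^1_tH\times L^2_tV'$, then the solutions converge in probability in $C_tH^{-s}\cap L^2_tH^{1-s}$ for every $s>0$.
\item[iii)] In the same topologies, the solution is the limit of the vanishing viscosity approximations of Section \ref{sec:exist}.
\end{itemize}
\end{theorem}

Conditions \eqref{S} and \eqref{O} are unchanged when $g$ is multiplied by a constant, so the noise can be arbitrarily weak. Its paths lie in $C_tL^2_\loc$ by \cite[Section 2.1]{GL}. Compared with \cite[Theorem 1.1]{GL}, Theorem \ref{thm:main} removes the $L^1\cap L^2$ assumptions on the vorticity and on the force, gives pathwise uniqueness, and includes the Euler equations. It applies in particular to $\omega_0\in L^1\cap\dot H^{-1}$, the endpoint $p=1$, and to finite energy vortex sheets of arbitrary sign.

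Our second result goes in the opposite direction.

\begin{theorem}\label{thm:sharp}
Consider the Euler equations \eqref{euler}. Suppose that, for large $k$, either
\begin{itemize}
\item[a)] $\kappa(k)\lesssim(\log k)^{-\chi}$ for some $\chi>1$, or
\item[b)] $\kappa(k)\sim(\log k)^{-\chi}$ for some $\chi>1/2$.
\end{itemize}
Then there are a filtered probability space carrying $W$, an admissible force $F$, and two energy solutions $u^1,u^2$ with force $F$ and initial datum $0$, such that $\P(u^1\ne u^2)\ge1/2$. The norms $\|F_1\|_{L^1_tL^2}$ and $\|F_2\|_{L^2_tV'}$ are bounded by a deterministic constant, and $F_2=0$ in case a).
\end{theorem}

For the spectrum \eqref{log} we have $\kappa(k)\sim(\log k)^{1-2\gamma}$ and $k^2g(k)/\kappa(k)\sim1/\log k$. For \eqref{power} we have $\kappa(k)\sim k^{-2\alpha}$. The two theorems therefore settle both families.

\begin{corollary}\label{cor}
For the noise \eqref{log}, energy solutions of \eqref{euler} are pathwise unique for all $u_0\in L^2$ and all admissible forces if and only if $\gamma\le3/4$. For the noise \eqref{power}, this property fails for every $\alpha\in(0,1)$.
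\end{corollary}

The force in Theorem \ref{thm:sharp} is random, and it is adapted to a filtration which may be larger than that of $W$. We do not obtain a counterexample with a deterministic force; see Section \ref{sec:open}.

\subsection{Strategy of proof}

In the energy balance, the noise acts on the frequency $k$ like a viscosity $\kappa(k)$. Since $\kappa(k)\to0$, the space $L^2$ is supercritical for every choice of noise. Condition \eqref{O} has a simple heuristic meaning. If $e_n$ is the $L^2$ norm of $u$ at frequency $2^n$, the Reynolds number at that frequency is $e_n/\kappa(2^n)$. A square summable sequence $e_n$ can make all these numbers large exactly when $\sum_n\kappa(2^n)^2<\infty$.

For Theorem \ref{thm:main} we measure the difference of two solutions in $H^{-1/2}$, half a derivative below the energy. After a symmetrization, the nonlinear term is controlled by the dissipation with a loss of exactly $\kappa^{-2}$. The energy bound makes very high frequencies negligible in $H^{-1/2}$, and this turns the loss into an Osgood modulus.

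For Theorem \ref{thm:sharp} we place Vishik's unstable vortex at a sequence of increasing length scales, so that a perturbation is amplified and passed from each scale to the next. The noise carries the vortex away, roughens it, and makes the amplification factors random. We let the vortex move with the large scales of $W$, restore its shape by a feedback force, and choose the current scale according to the size of the perturbation.

\subsection{Relations with the existing literature}

\emph{Coercivity of rough transport noise.} That Kraichnan noise dissipates negative Sobolev norms of the vorticity was discovered in \cite{CM} and developed in \cite{GGM,DGP,GLP}; see \cite{LT} for the torus. We use the Fourier description of this effect from \cite{GL,GGM}. The interpretation as an eddy viscosity goes back to Kraichnan \cite{Kra}. Constructing strong solutions from a stability estimate for viscous approximations follows \cite{BG}.

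\emph{Slightly supercritical equations.} Osgood arguments for the Euler equations are due to Yudovich \cite{Yud95}. Estimating differences in $H^{-1/2}$ and closing with Osgood's lemma is a known device for critical parabolic systems, see for instance \cite{DAZ}. Conditions resembling \eqref{O} occur in the regularity theory of hyperdissipative Navier--Stokes equations \cite{Tao,BMR}.

\emph{Non-uniqueness from instability.} The mechanism is Vishik's \cite{Vis}, extended to dissipative equations in \cite{ABC,AC}; we use the vortex of \cite{CFMS}. Stochastic versions for the 3D Navier--Stokes equations, with additive or linear multiplicative noise, appear in \cite{BJLZ,HZZ}. For rough transport noise, it is noted in \cite[Section 1.1]{GLP} that no supercritical counterexample to uniqueness was available.

\subsection{Notations and conventions}

We use $\hat f(\xi)=(2\pi)^{-1}\int fe^{-ix\cdot\xi}\d x$, $\<\xi\>=(1+|\xi|^2)^{1/2}$, $\xi^\perp=(-\xi_2,\xi_1)$ and $\Lambda=(-\Delta)^{1/2}$. The Leray projector is $\Pi$. Radial functions are identified with their profiles, and $k$ stands for $|\xi|$. We write $a\sim b$ if $a\lesssim b\lesssim a$. Velocity fields are real and divergence free, and $\omega,\theta$ denote the curls of $u,v$. Filtrations satisfy the usual conditions. The letter $M$ denotes a continuous local martingale starting at $0$, which may change from line to line.

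\section{Preliminaries}

\subsection{Structure of the noise}

By \cite[Section 2.1]{GL} we have $W=\sum_j\sigma_jB^j$, where the $B^j$ are independent Brownian motions and $\{\sigma_j\}$ is any smooth orthonormal basis of the Cameron--Martin space. Moreover $\sum_j\sigma_j(x)\otimes\sigma_j(y)=Q(x-y)$ and $Q(0)=2\kappa(0)I$. We take each $\hat\sigma_j$ compactly supported.

Since $\kappa'(k)=-kg(k)/4$, Assumption \ref{ass} gives $\kappa(k)\lesssim\kappa(2k)$ and $g\lesssim\<\xi\>^{-2}$. Under \eqref{S}, $\kappa$ is slowly varying, as is $r$. In that case $\kappa(3k)/\kappa(k)\to1$, and for every $s>0$
\begin{equation}\label{slow}
\frac{\kappa(k')}{\kappa(k)}+\frac{r(k')}{r(k)}\lesssim_s\Big(\frac{\<k\>}{\<k'\>}\Big)^s\quad(k'\le k),\qquad H\hookrightarrow H^{-s},\qquad V\hookrightarrow H^{1-s}.
\end{equation}
We always assume that $r\equiv1$ or that \eqref{S} holds. In both cases $V\hookrightarrow L^2$.

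Put $G_ju=\Pi(\omega\sigma_j^\perp)$, so that $\curl G_ju=\sigma_j\cdot\nabla\omega$. By Plancherel's theorem,
\begin{equation}\label{gain}
|\xi|^2\sum_j|\widehat{G_ju}(\xi)|^2=\frac1{2\pi}\int g(\eta)|P_\eta\xi|^2|\hat\omega(\xi+\eta)|^2\,\d\eta .
\end{equation}
Splitting at $|\xi|=|\xi'|/2$ shows that $\int\<\xi\>^{-4}g(\xi'-\xi)\,\d\xi\lesssim\<\xi'\>^{-2}$. Hence
\begin{equation}\label{HS}
\sum_j\|G_ju\|_{H^{-2}}^2\lesssim\|u\|_{L^2}^2 .
\end{equation}
For a radial weight $\mu$ let $\|u\|_\mu^2=\int\mu|\hat u|^2\d\xi$ and $m=\mu/k^2$. We have $P_\eta(\xi+\eta)=P_\eta\xi$ and $\frac1{2\pi}\int g|P_\eta\xi|^2\d\eta=2\kappa(0)k^2$. Therefore \eqref{gain} gives
\begin{gather*}
2\kappa(0)\<\Delta u,u\>_\mu+\sum_j\|G_ju\|_\mu^2=\int A_\mu|\hat\omega|^2\,\d\xi,\\
A_\mu(\xi):=\frac1{2\pi}\int g(\eta)|P_\eta\xi|^2\big(m(\xi+\eta)-m(\xi)\big)\,\d\eta .
\end{gather*}

\begin{lemma}\label{lem:coercive}
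Suppose that either $\mu=1$, or \eqref{S} holds and $\mu\in\{r,\<\cdot\>^{-1}\}$. Then there are $c,C>0$ such that, whenever $\int\mu\<\xi\>^2|\hat u|^2\d\xi<\infty$,
\begin{equation}\label{coercive}
2\kappa(0)\<\Delta u,u\>_\mu+\sum_j\|G_ju\|_\mu^2\le-c\int\mu\kappa\<\xi\>^2|\hat u|^2\,\d\xi+C\|u\|_\mu^2 .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to show that $A_\mu\le-c\kappa\mu$ for large $k$ and that $A_\mu$ is bounded above.

Let $\mu=1$. The Fourier series of the Poisson kernel gives
\[
\frac1{2\pi}\int_0^{2\pi}\frac{\sin^2\phi\,\d\phi}{k^2+\rho^2+2k\rho\cos\phi}=\frac1{2\max(k,\rho)^2}.
\]
Consequently
\[
A_1(\xi)=-\frac1{4\pi}\int_{|\eta|>k}g(\eta)\Big(1-\frac{k^2}{|\eta|^2}\Big)\d\eta\le-\frac32\kappa(2k)\le-c\kappa(k).
\]

In the other cases, note that $|P_\eta\xi|^2m(\xi+\eta)\le\mu(\xi+\eta)\le1$, so $A_\mu\le\|g\|_{L^1}$. For $k\to\infty$ we split the integral into three parts.

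On $|\eta|\le k/2$ the factor $g(\eta)|P_\eta\xi|^2$ is even in $\eta$, and $|D^2m(\xi+\eta)|\lesssim m(k)/k^2$. By Taylor's formula this part is at most $Cm(k)\int_0^ks^3g(s)\,\d s$. By \eqref{S} and \eqref{slow}, the last integral is $o(k^2\kappa(k))$, so this part is at most $o(\kappa\mu)$.

On $k/2<|\eta|\le3k$ we have $g(\eta)=o(\kappa(k)/k^2)$, and $\int_{|\xi'|\le4k}\mu\,\d\xi'\lesssim k^2\mu(k)$. This part is also at most $o(\kappa\mu)$.

On $|\eta|>3k$ we have $m(\xi+\eta)\le m(k)/4$, so this part is at most $-\frac32\kappa(3k)\mu(k)$. Altogether $A_\mu\le-\kappa\mu$ for large $k$.
\end{proof}

\subsection{Solution concept and viscous approximations}

Define the divergence free field $\cN(u,v)$ by $\curl\cN(u,v)=\frac12(\cR u\cdot\nabla\theta+\cR v\cdot\nabla\omega)$. With $h=r/k^2$ and $p+q=\xi$, this reads
\begin{equation}\label{symbol}
\widehat{\curl\cN(u,v)}(\xi)=\frac1{4\pi}\int(p^\perp\cdot q)\big(h(p)-h(q)\big)\hat\omega(p)\hat\theta(q)\,\d p .
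\end{equation}
If $|p|\le|q|$, then $|p^\perp\cdot q|\le|p||\xi|$. Also $|h(p)-h(q)|\lesssim r(p)|\xi||p|^{-2}|q|^{-1}$, because $|h'|\lesssim r/k^3$. By symmetry,
\begin{equation}\label{crude}
|\widehat{\cN(u,v)}(\xi)|\lesssim|\xi|\int r(|p|\wedge|q|)\,|\hat u(p)||\hat v(q)|\,\d p .
\end{equation}
Thus $\cN$ is bounded from $L^2\times L^2$ to $H^{-3}$. By the Sobolev product rule it is also bounded from $H^{-1/4}\times H^{3/4}$ to $H^{-3/2}$. For $r\equiv1$ we have $\cN(u,u)=\Pi\,{\rm div}(u\otimes u)$.

As in \cite{GL,CM,BG}, the equation is understood in It\^o form. We allow forces in the space $\cY:=L^1_tH^{-1/2}+L^2_tH^{-3/2}$, which contains $L^1_tH+L^2_tV'$.

\begin{definition}\label{def:sol}
Let $F$ be progressively measurable with paths in $\cY$. An energy solution of System \ref{sys} is a progressively measurable process $u$, whose paths lie in $\cX$ and are weakly continuous in $H$, such that
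\begin{equation}\label{ito}
\d u+\sum_jG_ju\,\d B^j=\big[\kappa(0)\Delta u-\nu\Lambda^\beta u-\cN(u,u)+F\big]\d t
\end{equation}
holds in integral form in $H^{-3}$.
\end{definition}

Equivalently, the vorticity equation holds against test functions in $C_c^\infty$. By the \emph{$\eps$-viscous equation} we mean \eqref{ito} with the additional drift $\eps\Delta u$.

\begin{proposition}\label{prop:viscous}
Let $\eps>0$, let $u_0\in H^1$ be $\F_0$-measurable, and let $F$ be an admissible force with paths in $L^2_tL^2$. Then the $\eps$-viscous equation has a unique solution with paths in $C_tH^1\cap L^2_tH^2$. For all $a,\lambda>0$,
\begin{equation}\label{energy}
\P\big(\|u\|_\cX^2>\lambda\big)\le\frac{C(a)}\lambda+\P\big(\|u_0\|_H+\|F_1\|_{L^1_tH}+\|F_2\|_{L^2_tV'}\ge a\big),
\end{equation}
where $C(a)$ does not depend on $\eps$.
\end{proposition}

\begin{proof}
We use the triple $H^2\subset H^1\subset L^2$ and give $H^1$ the equivalent norm $(\|u\|_H^2+\|\omega\|_{L^2}^2)^{1/2}$. By \cite[Section 3]{AV}, a coercive equation with linear gradient noise is globally well-posed in this triple if its quadratic drift is bounded from $H^{3/2}\times H^{3/2}$ to $L^2$.

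Here $\cN(u,u)=\Pi(\omega(\cR u)^\perp)$, so the bound on the drift follows from $H^{1/2}\subset L^4$. The field $\cN(u,u)$ is orthogonal to $u$ in both parts of the norm. Moreover $\sum_j\|\sigma_j\cdot\nabla\omega\|_{L^2}^2=2\kappa(0)\|\nabla\omega\|_{L^2}^2$, and \eqref{coercive} holds with $\mu=r$. So the term $\eps\Delta u$ makes the equation coercive. After localizing the data, the first claim follows.

It\^o's formula and \eqref{coercive} give, with constants independent of $\eps$,
\[
\d\|u\|_H^2+c\|u\|_V^2\,\d t\le\big[(C+\|F_1\|_H)(1+\|u\|_H^2)+C\|F_2\|_{V'}^2\big]\d t+\d M .
\]
Let $\Xi_t=\exp(-Ct-\int_0^t\|F_1\|_H\,\d s)$. Until the sum of the norms of the data reaches $a$, the process
\[
\Xi_t(1+\|u_t\|_H^2)+c\int_0^t\Xi\|u\|_V^2\,\d s+C\Big(a^2-\int_0^t\|F_2\|_{V'}^2\,\d s\Big)
\]
is a nonnegative local supermartingale. The maximal inequality yields \eqref{energy}.
\end{proof}

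\section{Proof of Theorem \ref{thm:main}}

In this section we assume \eqref{S} and \eqref{O}.

\subsection{The nonlinear estimate}

For a field $v$ we set
\[
Y(v)=\int\<\xi\>^{-1}|\hat v|^2\d\xi,\qquad D(v)=\int\kappa\<\xi\>|\hat v|^2\d\xi,\qquad Z(v)=\int\kappa^{-2}\<\xi\>^{-1}|\hat v|^2\d\xi .
\]
Thus $Y(v)=\|v\|_{H^{-1/2}}^2$, and $D(v)$ is the corresponding dissipation in \eqref{coercive}.

\begin{lemma}\label{lem:tri}
For $u,v\in V$ we have $|\<\cN(u,v),v\>_{H^{-1/2}}|\lesssim\|u\|_V\,D(v)^{1/2}Z(v)^{1/2}$.
\end{lemma}

\begin{proof}
Let $m=k^{-2}\<k\>^{-1}$. The pairing is the integral of \eqref{symbol} against $m(\xi)\hat\theta(-\xi)$. We view it as an integral over $(q,\xi)$, with $p=\xi-q$; it converges absolutely because $u\in L^2$ and $v\in H^{1/2}$. Put $k_*=\max(|q|,|\xi|)$.

\emph{Step 1.} We claim that
\begin{equation}\label{tri1}
|\<\cN(u,v),v\>_{H^{-1/2}}|\lesssim\iint r(|p|\wedge|q|)\,\frac{|p|}{\<k_*\>}\,|\hat u(p)||\hat v(q)||\hat v(\xi)|\,\d q\,\d\xi .
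\end{equation}
On $\{|p|>k_*/4\}$ this follows from the pointwise bound behind \eqref{crude}, since $|\xi|/\<\xi\>\le k_*/\<k_*\>\le4|p|/\<k_*\>$.

On $\{|p|\le k_*/4\}$ we have $|q|\sim|\xi|\sim k_*$, and we treat the two terms of \eqref{symbol} separately. The term with $h(q)$ has integrand at most
\[
Cr(q)\frac{|p|^2}{k_*\<k_*\>}|\hat u(p)||\hat v(q)||\hat v(\xi)|,
\]
which is admissible in \eqref{tri1}. In the term with $h(p)$ we substitute $(q,\xi)\mapsto(-\xi,-q)$. This preserves the region, the frequency $p$ and the product $\hat\theta(q)\hat\theta(-\xi)$, and it changes the sign of $p^\perp\cdot q$. Hence $m(\xi)$ may be replaced by $\frac12(m(\xi)-m(q))$, which is $O(|p|k_*^{-3}\<k_*\>^{-1})$. The remaining factors are bounded by $r(p)k_*^3|\hat u(p)||\hat v(q)||\hat v(\xi)|$. This proves \eqref{tri1}.

\emph{Step 2.} Since $|\hat u|$ is even and $r$ is nonincreasing, we may restrict \eqref{tri1} to $|q|\le|\xi|$ at the cost of a factor $2$. There $|p|\le2|\xi|$, so $\kappa(p)\gtrsim\kappa(\xi)$ and $r(p)\gtrsim r(\xi)$. As $r\le1$, it follows that $r(|p|\wedge|q|)r(p)^{-1/2}\lesssim(r(q)/r(\xi))^{1/2}$. Define
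\[
a(p)=(r\kappa)^{1/2}|p||\hat u(p)|,\qquad b(\xi)=(\kappa\<\xi\>)^{1/2}|\hat v(\xi)|,\qquad c(q)=\kappa^{-1}\<q\>^{-1/2}|\hat v(q)| .
\]
By \eqref{slow}, the integrand in \eqref{tri1} is at most a constant times
\[
\Big(\frac{r(q)}{r(\xi)}\Big)^{1/2}\frac{\kappa(q)}{\kappa(\xi)}\frac{\<q\>^{1/2}}{\<\xi\>^{3/2}}\,a(p)b(\xi)c(q)\lesssim a(\xi-q)c(q)\,\frac{b(\xi)}{\<\xi\>}.
\]
Finally, $\iint a(\xi-q)^2c(q)^2\le\|u\|_V^2Z(v)$ and $\iint_{|q|\le|\xi|}b(\xi)^2\<\xi\>^{-2}\le\pi D(v)$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

Define $\varpi(y)=y\,\kappa(y^{-2})^{-2}$ for $y>0$, and $\varpi(0)=0$. Then $\varpi(y)\ge y/\kappa(0)^2$. At $k=y^{-2}$ we have $\varpi'(y)=\kappa^{-2}(1-k^2g/\kappa)$, so by \eqref{S} the function $\varpi$ increases on some interval $[0,2y_*]$. Condition \eqref{O} says precisely that
\begin{equation}\label{osgood}
\int_0^{y_*}\frac{\d y}{\varpi(y)}=\infty .
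\end{equation}
For $k\ge N>0$, \eqref{slow} gives $\kappa(k)^{-2}\<k\>^{-1}\lesssim\kappa(N)^{-2}N^{-1/2}r(k)$. Splitting $Z(v)$ at the frequency $N=Y(v)^{-2}$, we obtain
\begin{equation}\label{interp}
Z(v)\lesssim\kappa(N)^{-2}\big(Y(v)+N^{-1/2}\|v\|_H^2\big)=(1+\|v\|_H^2)\,\varpi(Y(v)).
\end{equation}

\subsection{Pathwise uniqueness and stability}

\begin{proposition}\label{prop:stab}
Let $u^n,\tilde u^n$ be energy solutions driven by the same $W$, with forces $F^n,\tilde F^n$. Suppose that $\|u^n\|_\cX+\|\tilde u^n\|_\cX$ is bounded in probability, and that
\[
\|u^n_0-\tilde u^n_0\|_{H^{-1/2}}+\|F^n-\tilde F^n\|_\cY\to0\quad\text{in probability}.
\]
Then $u^n-\tilde u^n\to0$ in probability in $C_tH^{-s}\cap L^2_tH^{1-s}$ for every $s>0$.
\end{proposition}

\begin{proof}
We drop the index $n$ and put $v=u-\tilde u$. The nonlinear term in the equation for $v$ is $\cN(u+\tilde u,v)$. By \eqref{slow}, $v\in L^2_tH^{3/4}$ and $u+\tilde u\in L^\infty_tH^{-1/4}$, so the whole drift lies in $\cY$. By \eqref{coercive} with $\mu=\<\cdot\>^{-1}$, we have $\sum_j\|G_jv\|_{H^{-1/2}}^2\lesssim\|v\|_{H^{1/2}}^2$. Hence It\^o's formula in the triple $H^{1/2}\subset H^{-1/2}\subset H^{-3/2}$ applies \cite{Par}, and $Y_t=Y(v_t)$ is continuous.

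The term $\nu\Lambda^\beta v$ has a favourable sign. Using \eqref{coercive} and Lemma \ref{lem:tri},
\[
\d Y\le\big[-cD(v)+CY+C\|u+\tilde u\|_VD(v)^{1/2}Z(v)^{1/2}\big]\d t+\d\Psi+\d M,
\]
where $\Psi_t=Y_0+2\int_0^t|\<F-\tilde F,v\>_{H^{-1/2}}|\,\d s$. By Young's inequality and \eqref{interp},
\begin{equation}\label{dY}
\d Y\le A\,\varpi(Y)\,\d t+\d\Psi+\d M,\qquad A=C(1+\|v\|_H^2)(1+\|u+\tilde u\|_V^2).
\end{equation}
By hypothesis $\int_0^TA\,\d t$ is bounded in probability, and $\Psi_T\to0$ in probability.

Fix $0<\delta<\eta\le y_*$ and $a>0$, and let $\Phi(y)=\int_\delta^{\delta+y}\d s/\varpi(s)$. On $[0,\eta]$ this function is $C^2$ and concave, with $\Phi'\varpi\le1$ and $\Phi'\le\kappa(0)^2/\delta$. Let $\tau\le T$ be the first time at which $Y\ge\eta$, or $\int_0^tA\,\d s\ge a$, or $\Psi\ge\delta$. It\^o's formula, localization and Fatou's lemma give
\[
\E\big[\mathbf 1_{\{Y_0<\delta\}}\Phi(Y_\tau)\big]\le a+\kappa(0)^2 .
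\]
Therefore
\[
\P\Big(\sup_{t\le T}Y_t\ge\eta\Big)\le\P\Big(\int_0^TA\,\d t\ge a\Big)+\P(\Psi_T\ge\delta)+\frac{a+\kappa(0)^2}{\Phi(\eta)} .
\]
Let $n\to\infty$, then $\delta\to0$, which sends $\Phi(\eta)$ to infinity by \eqref{osgood}, and finally $a\to\infty$. This gives convergence in $C_tH^{-1/2}$. The other topologies follow by interpolation with the bound in $\cX$ and \eqref{slow}.
\end{proof}

\subsection{Strong existence}\label{sec:exist}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Uniqueness is Proposition \ref{prop:stab} for constant sequences.

For existence, let $u^\eps$ solve the $\eps$-viscous equation with data
\[
u_0^\eps=e^{\eps\Delta}u_0,\qquad F^\eps=e^{\eps\Delta}\big(F_1\mathbf 1_{\{\|F_1\|_H\le1/\eps\}}+F_2\big).
\]
These data converge to $(u_0,F)$ in $H\times(L^1_tH+L^2_tV')$, and the norms in \eqref{energy} are at most those of $(u_0,F_1,F_2)$. So $\|u^\eps\|_\cX$ is bounded in probability.

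Now $u^\eps$ is an energy solution of \eqref{ito} with force $F^\eps+\eps\Delta u^\eps$, and $\|\eps\Delta u^\eps\|_\cY\lesssim\eps\|u^\eps\|_\cX$. By Proposition \ref{prop:stab}, $u^\eps$ is Cauchy in probability in $C_tH^{-s}\cap L^2_tH^{1-s}$ as $\eps\to0$. Its limit $u$ is progressively measurable and satisfies \eqref{energy} by lower semicontinuity. In particular its paths lie in $\cX$ and are weakly continuous in $H$. Since $u^\eps\to u$ in $L^2_tL^2$, the bounds \eqref{HS} and \eqref{crude} allow us to pass to the limit in every term of \eqref{ito}. This proves i) and iii).

Finally, ii) follows from \eqref{energy} and Proposition \ref{prop:stab}.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}

From now on $r\equiv1$ and $\nu=0$. We measure perturbations of the vorticity in $E=L^{4/3}(\R^2)$, whose norm we write $\|\cdot\|$. Recall that $\curl^{-1}$ maps $E$ boundedly into $L^4\cap W^{1,4/3}_\loc$.

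\subsection{A robust form of linear instability}

We rely on the following version of Vishik's theorem.

\begin{theorem}[{\cite[Theorem 2.3]{CFMS}}]\label{thm:vortex}
There is a radial $\bar\Omega\in C_c^\infty(\R^2)$ of zero mean with the following property. Let $\bar U=\curl^{-1}\bar\Omega\in C_c^\infty$. Then the operator
\[
L\theta=-\bar U\cdot\nabla\theta-K\theta,\qquad K\theta=(\curl^{-1}\theta)\cdot\nabla\bar\Omega,
\]
has a compactly supported eigenfunction in $L^2$ whose eigenvalue has positive real part.
\end{theorem}

On $E$, the operator $-\bar U\cdot\nabla$ generates a group of isometries and $K$ is compact. By Duhamel's formula, $e^{L}$ is an isometry plus a compact operator \cite[Theorem C.7]{EN}. Its spectrum outside the unit disc therefore consists of isolated eigenvalues of finite multiplicity, and it is nonempty by Theorem \ref{thm:vortex}. Taking a Riesz projection, we find a real projection $\sP\neq0$ of finite rank commuting with $e^{tL}$, and constants $0<a_1<a_2$ and $C_0$, such that
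\begin{equation}\label{dich}
\|e^{tL}(1-\sP)\|\le C_0e^{a_1t},\qquad\|e^{-tL}\sP\|\le C_0e^{-a_2t}\qquad(t\ge0).
\end{equation}
Fix $\delta\in(0,1)$ with $C_0\|K\|/a_2\le1/(4\delta)$, and define the cone
\[
\cC=\{\theta\in E\setminus\{0\}:\|\sP\theta\|\ge\delta\|\theta\|\}.
\]
Let $\cS(\epsilon)$ be the set of rescalings $S\theta=a\,\theta(\lambda\,\cdot)$ with $|a-1|,|\lambda-1|\le\epsilon$. For $\phi\in C_c^\infty$ write $L^*\phi=\bar U\cdot\nabla\phi-K^*\phi\in L^4$.

\begin{lemma}\label{lem:robust}
There are $T_0\ge1$, $M_0\ge2$, $\epsilon_0>0$ and finitely many $\phi_j\in C_c^\infty$ with the following property. Let $\theta:[0,T_0]\to E$ be weakly continuous with $\theta_0\in\cC$, and suppose that for all $t$ and $j$
\begin{gather}
\|\theta_t\|\le(1+\epsilon_0)\|\theta_0\|+\int_0^t\|K\theta_s\|\,\d s,\label{H1}\\
\Big|\<\theta_t-\theta_0,\phi_j\>-\int_0^t\<\theta_s,L^*\phi_j\>\,\d s\Big|\le\epsilon_0\|\theta_0\|.\label{H2}
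\end{gather}
Then, for every $S\in\cS(\epsilon_0)$,
\begin{equation}\label{amplify}
S\theta_{T_0}\in\cC,\qquad2\|\theta_0\|\le\|S\theta_{T_0}\|\le M_0\|\theta_0\|.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the exact evolution.} Let $\|\theta_0\|\le1$ and $\|\sP\theta_0\|\ge\delta$, and put $A=\|\sP e^{T_0L}\theta_0\|$. By \eqref{dich}, $\|e^{tL}\sP\theta_0\|\le C_0e^{-a_2(T_0-t)}A$ for $0\le t\le T_0$. Hence $A\ge\delta e^{a_2T_0}/C_0$ and
\[
\int_0^{T_0}\|Ke^{tL}\theta_0\|\,\d t\le\frac A{4\delta}+\frac{C_0\|K\|}{a_1}e^{a_1T_0}.
\]
Since $a_1<a_2$, we can fix $T_0\geq1$ so that, for all such $\theta_0$,
\begin{equation}\label{exact}
A\ge4\|\sP\|,\qquad1+\int_0^{T_0}\|Ke^{tL}\theta_0\|\,\d t\le\frac A{2\delta}.
\end{equation}

\emph{Step 2: compactness.} For small $\epsilon_0$, Gr\"onwall's lemma and \eqref{H1} give $\sup_t\|\theta_t\|\le2e^{\|K\|T_0}\|\theta_0\|$. So the upper bound in \eqref{amplify} holds with $M_0=4e^{\|K\|T_0}$.

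Let $(\phi_j)_{j\ge1}\subset C_c^\infty$ be dense in $W^{1,4}$. Suppose that, for every large $n$, the lemma fails with $\epsilon_0=1/n$ and $\phi_1,\dots,\phi_n$. Let $\theta^n$ and $S_n$ witness this, with $\|\theta_0^n\|=1$. By \eqref{H2}, each function $t\mapsto\<\theta^n_t,\phi_j\>$ is within $1/n$ of a Lipschitz function, with Lipschitz constant independent of $n\ge j$. So along a subsequence $\theta^n_t\rightharpoonup\theta_t$ in $E$ for every $t$.

The limit is a bounded weak solution of $\partial_t\theta+\bar U\cdot\nabla\theta=-K\theta$. As $\bar U$ is smooth, it equals $e^{tL}\theta_0$. Moreover $\|\theta_0\|\le1$ and $\|\sP\theta_0\|\ge\delta$, so \eqref{exact} applies. We have $S_n\theta^n_{T_0}\rightharpoonup\theta_{T_0}$ and $\|S_n\|\to1$. Since $\sP$ and $K$ are compact, \eqref{H1} and \eqref{exact} give
\[
\|\sP S_n\theta^n_{T_0}\|\to A\ge4\|\sP\|,\qquad\limsup_n\|S_n\theta^n_{T_0}\|\le\frac A{2\delta}.
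\]
Thus \eqref{amplify} holds for large $n$, a contradiction.
\end{proof}

\subsection{One amplification step}

Let $w(y)=\<y\>^6$ and $\|\zeta\|_w^2=\int\zeta^2w\,\d y$. Define the Reynolds number $R$ of a noise by
\[
R^{-1}=\frac1{8\pi}\int g(\eta)\,(1\wedge|\eta|^2)\,\d\eta .
\]

\begin{proposition}\label{prop:step}
There are constants $\epsilon_1,\epsilon_2,R_0,C_1,c_1>0$, independent of the noise, such that the following holds whenever $R\ge R_0$ and $0<\eps\le R^{-1}$. Let $X_0\in\R^2$ and $u^1_0,u^2_0\in H^1$ be $\F_0$-measurable, and suppose that
\begin{equation}\label{prepared}
\|\omega^1_0(X_0+\cdot)-\bar\Omega\|_w\le\epsilon_1,\qquad\theta_0:=(\omega_0^2-\omega_0^1)(X_0+\cdot)\in\cC,\qquad\|\theta_0\|\le\epsilon_1 .
\end{equation}
Then there are a process $X$ and a progressively measurable force $F$ on $[0,T_0]$ with these properties.
\begin{itemize}
\item[i)] $X-X_0$ is a continuous martingale with $\d\Tr[X]\le4\kappa(0)\,\d t$. Almost surely,
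\begin{equation}\label{force}
\int_0^{T_0}\|F_t\|_{L^2}^2\,\d t+\sup_{t\le T_0,\,|\xi|\le1}|\hat F_t(\xi)|\le C_1 .
\end{equation}
\item[ii)] Let $u^1,u^2$ solve the $\eps$-viscous equation with force $F$, and put $\theta_t=(\omega^2_t-\omega^1_t)(X_t+\cdot)$. With conditional probability at least $1-C_1e^{-c_1R}$ given $\F_0$, every $S\in\cS(\epsilon_2)$ satisfies \eqref{amplify} and
\begin{equation}\label{restore}
\|S[\omega^1_{T_0}(X_{T_0}+\cdot)]-\bar\Omega\|_w\le\epsilon_1 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
We choose $\epsilon_1\le1$ small first, then $\epsilon_2$ small and $R_0$ large. The constants implicit in $\lesssim$ depend only on $\bar\Omega$ and on the objects in Lemma \ref{lem:robust}.

\emph{Step 1: the moving frame.} Choose the basis so that each $\hat\sigma_j$ is supported in $\{|\xi|\le1\}$ or in $\{|\xi|\ge1\}$. Put $\sigma_j^<=\sigma_j$ in the first case and $\sigma_j^<=0$ in the second. Let $X$ solve $\d X=\sum_j\sigma_j^<(X)\,\d B^j$. This equation has Lipschitz coefficients, and $X$ has the property stated in i). The fields $\tau_j(y)=\sigma_j(X+y)-\sigma_j^<(X)$ satisfy
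\[
\sum_j|\tau_j(y)|^2=\frac1{2\pi}\int_{|\eta|>1}g\,\d\eta+\frac1\pi\int_{|\eta|\le1}g\,(1-\cos(\eta\cdot y))\,\d\eta\le\frac4R\<y\>^2 .
\]
We use a tilde for translation by $X$, so that $\tilde\rho=\rho(X+\cdot)$. Suppose that a scalar $\rho$ solves
\begin{equation}\label{scalar}
\d\rho+\d W\cdot\nabla\rho=(\kappa(0)\Delta\rho+f)\,\d t
\end{equation}
in distributions. The It\^o--Wentzell formula \cite{Kry11} gives, for a test function $\varphi$,
\[
\d\<\tilde\rho,\varphi\>=\<\tilde f,\varphi\>\,\d t+\frac12\sum_j\<\tilde\rho,\tau_j\otimes\tau_j:D^2\varphi\>\,\d t+\sum_j\<\tilde\rho,\tau_j\cdot\nabla\varphi\>\,\d B^j .
\]
By Minkowski's inequality, this has the form
\begin{equation}\label{frame}
\begin{gathered}
\d\<\tilde\rho,\varphi\>=\big(\<\tilde f,\varphi\>+e\big)\d t+\d M,\\
|e|\lesssim R^{-1}\big\<|\tilde\rho|,\<y\>^2|D^2\varphi|\big\>,\qquad\frac{\d[M]}{\d t}\lesssim R^{-1}\big\<|\tilde\rho|,\<y\>|\nabla\varphi|\big\>^2 .
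\end{gathered}
\end{equation}

\emph{Step 2: the force.} Let $\bar u\in C_tH^1\cap L^2_tH^2$ solve the linear coercive equation
\[
\d\bar u+\sum_jG_j\bar u\,\d B^j=\big[\kappa(0)\Delta\bar u+(\Delta-20)z\big]\d t,\qquad z:=\bar u-\bar U(\cdot-X),\qquad\bar u_0=u_0^1 .
\]
Put $\bar\omega=\curl\bar u$, $\zeta=\bar\omega(X+\cdot)-\bar\Omega$ and $Y=\|\zeta\|_w^2$. Then $\bar\omega$ solves \eqref{scalar} with $f=(\Delta-20)\curl z$. By It\^o's formula \cite{Kry13}, $\bar\omega^2$ solves \eqref{scalar} with source $2\bar\omega f$.

Expand the square in $Y$, and apply \eqref{frame} to the pairs $(\rho,\varphi)=(\bar\omega^2,w)$ and $(\bar\omega,\bar\Omega w)$. The source terms add up to $2\<(\Delta-20)\zeta,\zeta w\>$. Since $\Delta w\le36w$ and $\<y\>|\nabla w|+\<y\>^2|D^2w|\lesssim w$, we obtain
\begin{equation}\label{dzeta}
\d Y\le-\big(4Y+2\|\nabla\zeta\|_{L^2}^2\big)\d t+\d\cE,\qquad\d\cE=e\,\d t+\d M,
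\end{equation}
with $|e|\lesssim(1+Y)/R$ and $\d[M]\lesssim(1+Y)^2\,\d t/R$. To justify the unbounded weight, one first uses $w/(1+\eta w)$, which satisfies the same differential inequalities, and then lets $\eta\to0$. This also shows that $Y$ is finite and continuous.

Let $\tau\le T_0$ be the first time at which $Y_t+\int_0^t\|\nabla\zeta\|_{L^2}^2\,\d s$ reaches $2\epsilon_1^2$, and define
\[
F=\mathbf 1_{[0,\tau]}\big[\cN(\bar u,\bar u)-\eps\Delta\bar u+(\Delta-20)z\big].
\]
By uniqueness in Proposition \ref{prop:viscous}, $u^1=\bar u$ on $[0,\tau]$.

We have $\|\<y\>\zeta\|_{L^1}\lesssim Y^{1/2}$, so $\hat\zeta$ is Lipschitz. It vanishes at $0$ because $z\in L^2$. Hence
\begin{equation}\label{z}
\|\hat z\|_{L^\infty}+\|z\|_{H^1}\lesssim Y^{1/2}.
\end{equation}
On $[0,\tau]$, the field $\bar u$ is therefore bounded in $L^\infty_tH^1\cap L^2_tH^2$ by a deterministic constant. Together with \eqref{crude} and $\|\cN(\bar u,\bar u)\|_{L^2}\lesssim\|\bar u\|_{H^1}\|\bar u\|_{H^2}$, this proves \eqref{force}.

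For large $R$, the exponential martingale inequality shows that $\sup_{t\le\tau}|\cE_t|\le\epsilon_1^2/20$ outside an event of conditional probability $Ce^{-cR}$. When this bound holds, \eqref{dzeta} gives $\tau=T_0$ and
\[
Y_{T_0}\le e^{-4T_0}\epsilon_1^2+2\sup_t|\cE_t|\le\epsilon_1^2/4 .
\]
Choose $\epsilon_2\le\epsilon_0$ so that every $S\in\cS(\epsilon_2)$ has norm at most $3/2$ for $\|\cdot\|_w$ and satisfies $\|S\bar\Omega-\bar\Omega\|_w\le\epsilon_1/4$. Then \eqref{restore} follows.

\emph{Step 3: the perturbation.} Let $v=u^2-u^1$. The difference $\rho=\omega^2-\omega^1\in C_tL^2\cap L^2_tH^1$ solves \eqref{scalar} with
\[
f=\eps\Delta\rho-u^2\cdot\nabla\rho-v\cdot\nabla\omega^1 .
\]
Apply It\^o's formula \cite{Kry13} to $\int\psi_\eta(\rho)\,\d x$, where $\psi_\eta(s)=(\sqrt{s^2+\eta^2}-\eta)^{4/3}$. This function is convex, has bounded second derivative, and satisfies $|\psi_\eta'|\le\frac43\psi_\eta^{1/4}$. The transport terms and the martingale vanish, and the It\^o correction cancels the contribution of $\kappa(0)\Delta\rho$. Letting $\eta\to0$ we find
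\[
\|\rho_t\|\le\|\rho_0\|+\int_0^t\|v\cdot\nabla\omega^1\|\,\d s .
\]
Since $\theta=\tilde\rho$ and $\|v\|_{L^4}\lesssim\|\theta\|$, on $[0,\tau]$ this becomes
\[
\|\theta_t\|\le\|\theta_0\|+\int_0^t\big(\|K\theta\|+C\|\nabla\zeta\|_{L^2}\|\theta\|\big)\d s .
\]
As $\int_0^\tau\|\nabla\zeta\|_{L^2}\,\d s\lesssim\epsilon_1$, Gr\"onwall's lemma gives $\|\theta_t\|\lesssim\|\theta_0\|$ on $[0,\tau]$. For small $\epsilon_1$, \eqref{H1} then holds on this interval. The path $\theta$ is weakly continuous in $E$, being bounded in $E$ and continuous in $L^2$.

On $[0,\tau]$ we have $\tilde u^2=\bar U+\tilde z+\tilde v$, so
\[
\<\tilde f,\phi_j\>-\<\theta,L^*\phi_j\>=\eps\<\theta,\Delta\phi_j\>+\<\theta,(\tilde z+\tilde v)\cdot\nabla\phi_j\>-\<\tilde v\cdot\nabla\zeta,\phi_j\> .
\]
By \eqref{z}, $\|z\|_{L^4}+\|v\|_{L^4}\lesssim\epsilon_1$. The time integral of the right-hand side is thus $O((R^{-1}+\epsilon_1)\|\theta_0\|)$. In \eqref{frame} with $\varphi=\phi_j$, we have $|e|\lesssim\|\theta_0\|/R$ and $[M]_\tau\lesssim\|\theta_0\|^2/R$. For small $\epsilon_1$ and large $R$, the exponential martingale inequality gives \eqref{H2} on $[0,\tau]$, outside an event of conditional probability $Ce^{-cR}$. Off the two exceptional events $\tau=T_0$, and Lemma \ref{lem:robust} yields \eqref{amplify}.
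\end{proof}

\subsection{The cascade}

Fix $b\in(1,\chi)$ in case a), and $b\in(\frac{1+\chi}3,\chi)$ in case b). The second interval is nonempty precisely because $\chi>1/2$. Fix $\varrho>1$ with $\varrho^2<1+\epsilon_2$, and set
\[
\ell_n=\varrho^{-n},\qquad\Gamma_n=n^{-b}.
\]
The \emph{variables of level $n$}, starting at a stopping time $t_0$, are
\[
u'(s,y)=\frac{\ell_n}{\Gamma_n}\,u(t,\ell_ny),\qquad F'(s,y)=\frac{\ell_n^3}{\Gamma_n^2}\,F(t,\ell_ny),\qquad t=t_0+\frac{\ell_n^2}{\Gamma_n}s .
\]
In these variables the $\eps$-viscous equation keeps its form. The viscosity becomes $\eps/\Gamma_n$, and the noise has spectrum $\Gamma_n^{-1}\ell_n^{-2}g(\cdot/\ell_n)$. Its Reynolds number is $R_n=\Gamma_n/\eps_n$, where
\[
\eps_n:=\frac1{8\pi}\int g(\eta)(1\wedge\ell_n^2|\eta|^2)\,\d\eta\le\kappa(\ell_n^{-1/2})+\kappa(0)\ell_n\lesssim n^{-\chi}.
\]
Thus $R_n\gtrsim n^{\chi-b}$, and $\eps_n$ decreases to $0$. Passing from level $n$ to level $n-1$ acts on centred vorticities by
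\[
S_n\theta=\varrho^2(1-1/n)^b\,\theta(\varrho\,\cdot).
\]
Let $J=\lceil\log_2M_0\rceil+2$. Choose $n_0$ so large that $R_n\ge R_0$ and $S_n\in\cS(\epsilon_2)$ for $n>n_0$, and
\begin{equation}\label{n0}
JC_1\sum_{n>n_0}e^{-c_1R_n}\le\frac14,\qquad JT_0\sum_{n>n_0}\frac{\ell_n^2}{\Gamma_n}\le T .
\end{equation}
Zero mean test functions are dense in $E$ and $\delta<1$. So there is $\theta_*\in C_c^\infty\cap\cC$ of zero mean with $\|\theta_*\|=1$.

\begin{proposition}\label{prop:cascade}
For each $N>n_0$ there are two solutions $u^{1,N},u^{2,N}$ of the $\eps_N$-viscous equation on $[0,T]$, with a common force $F_1^N+F_2^N$, such that:
\begin{itemize}
\item[i)] the initial data are deterministic and tend to $0$ in $L^2$;
\item[ii)] all $F_1^N$ take values in one weakly compact subset of $L^1_tL^2$, all $F_2^N$ take values in one ball of $L^2_tV'$, and $F_2^N=0$ in case a);
\item[iii)] there are $c_0,L_0>0$ and finitely many $\varphi_i\in C_c^\infty$, independent of $N$, with
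\[
\P\Big(\sup_{t\le T,\,|x|\le L_0}\max_i\big|\<\omega_t^{2,N}-\omega_t^{1,N},\varphi_i(\cdot-x)\>\big|\ge c_0\Big)\ge\frac12 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} Start at time $0$ and level $N$, with centre $X=0$. In the variables of that level take $\omega^1=\bar\Omega$ and $\omega^2=\bar\Omega+\epsilon_1M_0^{n_0-N}\theta_*$. The initial velocities have norm $O(\Gamma_N)$ in $L^2$, which proves i).

We apply Proposition \ref{prop:step} repeatedly, in the variables of the current level $n$. Each step starts from the final time, state and centre of the previous one. This is allowed because $\eps_N/\Gamma_n\le R_n^{-1}$ for $n\le N$. We maintain \eqref{prepared} together with
\begin{equation}\label{window}
\epsilon_1M_0^{n_0-n-2}\le\|\theta_0\|\le\epsilon_1M_0^{n_0-n},
\end{equation}
where $\theta_0$ is the perturbation at the beginning of the step. A step \emph{succeeds} if the event in Proposition \ref{prop:step}\,ii) occurs. After a successful step we stay at level $n$ if $\|\theta_0\|\le\epsilon_1M_0^{n_0-n-1}$, and we move to level $n-1$ otherwise. Apply \eqref{amplify} and \eqref{restore}, with $S$ the identity in the first case and $S=S_n$ in the second. In both cases they show that \eqref{prepared} and \eqref{window} hold for the next step.

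We stop when a step fails or when level $n_0$ is reached, and the force is zero afterwards. The size of the perturbation at least doubles at each successful step, so at most $J$ steps are spent at any level. By \eqref{n0}, we stop by time $T$, and we reach level $n_0$ with probability at least $3/4$.

\emph{Step 2: separation.} On reaching level $n_0$, the centred and rescaled perturbation satisfies $\|\theta\|\le\epsilon_1$ and $\|\sP\theta\|\ge\delta\epsilon_1M_0^{-2}$. The projection $\sP$ is given by finitely many functionals in $L^4$. Approximating them by test functions $\varphi_i$, we get $\max_i|\<\theta,\varphi_i\>|\ge c$. In the original variables the centre is a martingale with $\d\Tr[X]\le4\kappa(0)\,\d t$. So for large $L_0$ its final position lies in the ball of radius $L_0$ with probability at least $3/4$. Undoing the fixed scaling of level $n_0$ gives iii).

\emph{Step 3: size of the force.} For one step at level $n$, a change of variables gives
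\begin{equation}\label{cost}
\int\|F\|_{L^2}\,\d t=\Gamma_n\int_0^{T_0}\|F'\|_{L^2}\,\d s,\qquad
\int\|F\|_{V'}^2\,\d t\le\Gamma_n^3\int_0^{T_0}\!\!\int\frac{|\hat F'(\xi)|^2}{|\xi|^2\kappa(|\xi|/\ell_n)}\,\d\xi\,\d s .
\end{equation}
In case a) we put the whole force in $F_1^N$. By \eqref{force}, level $n$ contributes $O(n^{-b})$ to its norm, and this is summable.

In case b) we put the frequencies $|\xi|\le1/n$ of $F'$ in $F_1^N$, and the others in $F_2^N$. By \eqref{force}, level $n$ contributes $O(n^{-b-1})$ to $\|F_1^N\|_{L^1_tL^2}$. For $F_2^N$ we use $\kappa(|\xi|/\ell_n)\gtrsim n^{-\chi}$ when $|\xi|\le1$, and $|\xi|^2\kappa(|\xi|/\ell_n)\gtrsim n^{-\chi}$ when $|\xi|\ge1$. By \eqref{force} and \eqref{cost}, level $n$ contributes $O(n^{\chi-3b}\log n)$ to $\|F_2^N\|_{L^2_tV'}^2$. This is summable because $3b-\chi>1$.

Finally, for each $n_1$, the part of $F_1^N$ coming from the levels $n\le n_1$ is bounded in $L^2_tL^2$, uniformly in $N$ and in the sample. The rest is uniformly small in $L^1_tL^2$ when $n_1$ is large. Hence the possible values of $F_1^N$ form a uniformly integrable, relatively weakly compact subset of $L^1_tL^2$.
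\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By \eqref{energy}, the solutions $u^{i,N}$ are bounded in probability in $\cX$. By the equation, \eqref{HS}, \eqref{crude} and the uniform integrability of $F_1^N$, they are equicontinuous in $H^{-3}$ outside events of arbitrarily small probability. Since $k^2\kappa(k)\to\infty$, the embedding $V\subset L^2_\loc$ is compact. So their laws are tight in $C_tH^{-3}_\loc\cap L^2_tL^2_\loc$.

The two sets in Proposition \ref{prop:cascade}\,ii) are compact and metrizable in the weak topology. We may therefore apply Skorokhod's theorem to a subsequence of $(u^{1,N},u^{2,N},F_1^N,F_2^N,(B^j)_j)$. On a new probability space it converges almost surely to a limit $(u^1,u^2,F_1,F_2,(B^j)_j)$.

Equip this space with the augmented filtration generated by $u^1,u^2,\int_0^\cdot F_1\,\d s,\int_0^\cdot F_2\,\d s$ and the $B^j$. Independence of the Brownian increments from the past is preserved in the limit, so the $B^j$ are Brownian motions for this filtration. The forces have progressively measurable versions, being derivatives of adapted absolutely continuous processes, and they satisfy the required bounds. By lower semicontinuity $u^i\in\cX$ almost surely. Moreover $u^i$ is weakly continuous in $L^2$ and $u^i_0=0$.

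Test the vorticity equation with $\varphi\in C_c^\infty$. The viscous term tends to $0$ and the force terms converge by weak convergence. The remaining drift terms converge because $u^{i,N}\to u^i$ in $L^2_tL^2_\loc$. Since $g\lesssim\<\xi\>^{-2}$, for a ball $\mathcal B$ containing the support of $\varphi$ in its interior we have
\[
\sum_j\<\omega\nabla\varphi,\sigma_j\>^2\lesssim\|\omega\nabla\varphi\|_{H^{-1}}^2\lesssim_\varphi\|u\|_{L^2(\mathcal B)}^2 .
\]
So the stochastic integrands converge almost surely in $L^2_t\ell^2$, and the stochastic integrals converge in probability by \cite[Lemma 2.1]{DGT}. Thus $u^1$ and $u^2$ are energy solutions with force $F_1+F_2$.

The event in Proposition \ref{prop:cascade}\,iii) is defined by a closed condition in $C_tH^{-3}_\loc$. It therefore has probability at least $1/2$ in the limit, and on it $u^1\ne u^2$.
\end{proof}

\section{Open problems and future directions}\label{sec:open}

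Corollary \ref{cor} is a dichotomy for adapted forces. Our counterexample uses the randomness of the force in an essential way, both to follow the vortex and to regulate the perturbation. We do not know whether uniqueness in the energy class can fail with a deterministic force, or with $F=0$. Nor do we know what happens for $3/4<\gamma\le1$ if the force is restricted to $L^1_tL^2$. For general slowly varying $\kappa$, there is still a gap between the failure of \eqref{O} and the hypotheses of Theorem \ref{thm:sharp}.

The curl of our force contains the term $\Delta\zeta$, for which we have no $L^1_tL^p$ bound. So Theorem \ref{thm:sharp} does not decide whether the condition $p\ge1/(1-\alpha)$ of \cite{BG} is necessary for forces with curl in $L^1_tL^p$.

Finally, Theorem \ref{thm:main} requires finite energy, which excludes point vortices and some integrable vorticities. It would be interesting to know whether a single noise gives uniqueness for every finite measure $\omega_0$.

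\end{document}
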